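\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Hilb}{Hilb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Multiple points force ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A finite map $X^n\to\PP^{n+\ell}$ can have multiple points and singular points. Two classical theorems say that the former force the latter: that of Fulton and Hansen for double points, and that of Gaffney and Lazarsfeld for $\ell=0$. We prove the general statement. If $X$ is normal, $r$ distinct points have the same image, and $n\geq (r-1)(\ell+1)$, then the map has a point of multiplicity at least $r$. The bound is sharp, and no genericity or corank condition is imposed. We apply the theorem to multisecant linear spaces and to branches of projective varieties. We also study the variant in which multiplicity is replaced by the dimension of the local algebra.
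\end{abstract}

\maketitle

\section{Introduction}

Let $f:X^n\to\PP^{n+\ell}$ be a finite morphism from an irreducible normal complex projective variety, where $\ell\geq0$. An \emph{$r$-tuple point} of $f$ is a set of $r$ distinct points with the same image. The \emph{multiplicity} $e_f(x)$ is the length at $x$ of the preimage of a general $\ell$-plane through $f(x)$. If $X$ is smooth, or just Cohen--Macaulay, this is the Samuel multiplicity of the ideal of the fiber. It then counts the sheets that come together at $x$ after a general projection to $\PP^n$. We study the following question: in which dimensions does an $r$-tuple point force a point of multiplicity at least $r$?

The simplest singularity of multiplicity $r$ is the Morin singularity $A_{r-1}$, which has codimension $(r-1)(\ell+1)$. So the best answer one can hope for is
\begin{equation}\label{range}
n\geq (r-1)(\ell+1).
\end{equation}
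Two cases are classical. For $r=2$, Fulton and Hansen \cite{FH}, extending work of Johnson \cite{J}, proved that a map with a double point must ramify when $n\geq\ell+1$. For $\ell=0$, Gaffney and Lazarsfeld \cite{GL} proved that a covering of $\PP^n$ of degree at least $r$ has a point where $r$ sheets come together when $n\geq r-1$. Both theorems follow from connectedness, and both have consequences for fundamental groups of projective varieties; see \cite{FL}.

The relation between multiple points and higher ramification for $\ell>0$ was studied by Gaffney \cite{G83}, \cite{G88}, who tied it to the Hilbert scheme of points. To our knowledge the question above has remained open for general $r$ and $\ell$. The induction of \cite{GL} adds one sheet at a time, and it uses that the remaining sheets of a covering are present over every point. For $\ell>0$ they are present only over a subvariety, and one can lose them on the way.

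Our main result, Theorem~\ref{main}, answers the question: condition (\ref{range}) is sufficient for all $r$ and $\ell$, and it cannot be weakened. The proof has three ingredients. The first is Grothendieck's connectedness theorem \cite{SGA2}, which makes points of a fiber collide, as in \cite{FH} and \cite{GL}. The second is the study of multiple points through unfoldings and Hilbert schemes, which goes back to Gaffney. The third is a dichotomy. Either every branch of the space of $r$-tuple points is invariant under all permutations, and then the points can be brought together one by one. Or some collision creates more multiplicity than the number of colliding points. In that case we can give up one point, which gains $\ell$ dimensions, and this is enough room for the connectedness theorem to finish the proof.

Section~\ref{secants} contains applications to multisecant linear spaces and to branches of singular varieties.

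One can ask the same question for the dimension $\delta_f(x)$ of the local algebra. This number is at most $e_f(x)$, and for smooth $X$ the two agree for coverings and for Morin maps. Here our answer is not complete. In Section~\ref{length} we prove that (\ref{range}) suffices if $\ell\leq1$, or if $X$ is smooth and the corank is at most two, and that $n\geq r(\ell+1)-2$ always suffices for $\ell\geq1$. This leaves $\ell-1$ values of $n$ undecided for that variant.

\section{Singularities and multiple points}

\subsection{Three measures of a singularity}

Varieties are irreducible and defined over $\C$. Let $X$ be a normal variety of dimension $m$, and let $f$ be a morphism from $X$ to $\C^{m+\ell}$ or $\PP^{m+\ell}$. Put $I_f(x)=\mm_{f(x)}\OO_{X,x}$. The \emph{local algebra} of $f$ at $x$ is $\OO_{X,x}/I_f(x)$. Its dimension is denoted by $\delta_f(x)$, and its embedding dimension is the \emph{corank}.

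\begin{definition}
The map $f$ is of \emph{equidimensional type} at $x$ if $\delta_f(x)<\infty$ and $I_f(x)$ can be generated by $m$ elements. We set $\delta^+_f(x)=\delta_f(x)$ in this case, and $\delta_f^+(x)=\delta_f(x)+1$ otherwise.
\end{definition}

The number $e_f(x)$ is the colength of the ideal generated by $m$ general linear combinations of the generators of $I_f(x)$. Therefore
\begin{equation}\label{compare}
\delta_f(x)\leq\delta^+_f(x)\leq e_f(x),
\end{equation}
with equalities at points of equidimensional type. Here are some singularities of maps with smooth source, for large $\ell$.

\begin{center}
\begin{tabular}{l|c|c|c|c}
local algebra & $\delta$ & $\delta^+$ & $e$ & $\codim$\\ \hline\hline
$\C[x]/(x^r)$ & $r$ & $r$ & $r$ & $(r-1)(\ell+1)$\\
$\C[x,y]/(x^2,y^2)$ & 4 & 4 & 4 & $3\ell+4$\\
$\C[x,y]/(x,y)^2$ & 3 & 4 & 4 & $2\ell+4$\\
$\C[x,y,z]/(x,y,z)^2$ & 4 & 5 & 8 & $3\ell+9$
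\end{tabular}
\end{center}

\subsection{The unfolding}\label{unfolding}

Fix $r\geq2$. Let $X\subset\C^s$ be a normal affine variety of dimension $m$, let $f:X\to\C^{m+\ell}$ be a morphism, and let $o\in X$ be a point with $\delta_f(o)<\infty$. Let $V$ be the vector space of polynomial maps $\C^s\to\C^{m+\ell}$ of degree at most $d$. We take $d$ so large that $f\in V$, and that polynomials of degree at most $d$ interpolate on every subscheme of length at most $2(r^2+r)^s$. Consider
\[
F:\X=X\times V\longrightarrow \Y=\C^{m+\ell}\times V,\qquad F(x;\phi)=(\phi(x);\phi).
\]
Let $\X^{(k)}$ be the $k$-fold fiber power of $\X$ over $\Y$. Its points are the tuples $(x_1,\ldots,x_k;\phi)$ with $\phi(x_1)=\cdots=\phi(x_k)$. Its \emph{base point} is $(o,\ldots,o;f)$.

Germs are complex analytic, and are taken at the base point unless another point is named. A \emph{branch} is an irreducible component of a germ. We use representatives so small that $F$ is finite, branches have pure dimension, and the dimension of a germ is the dimension of its representative. All the spaces $\X^{(k)}$ are then finite over $\Y$. In particular, \emph{forgetting, repeating or permuting points preserves the dimension of a germ.} For a germ $Z\subset\X^{(k)}$ we write
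\[
\codim Z=\dim\X-\dim Z .
\]
For a locally closed set $Z$ this refers to the germ of its closure, and $\codim\emptyset=\infty$. Codimension in any other space will be spelled out.

We regard $\delta$ and $\delta^+$ as functions on $\X$, by $\delta(x;\phi)=\delta_\phi(x)$ and $\delta^+(x;\phi)=\delta^+_\phi(x)$.

\begin{lemma}\label{usc}
Let $w$ be $\delta$ or $\delta^+$, and suppose $\delta_\phi(z)<\infty$. If $\psi$ is close to $\phi$, and $x,y_1,\ldots,y_j$ are distinct points close to $z$ in one fiber of $\psi$, then $w_\phi(z)\geq w_\psi(x)+j$.
\end{lemma}

\begin{proof}
For $\delta$ this is the semicontinuity of the length of the fibers of a finite map. If $\phi$ is not of equidimensional type at $z$, the statement for $\delta^+$ follows from $\delta^+\leq\delta+1$. Otherwise, after reordering coordinates, $\phi=(g,h)$, where $g$ has $m$ components and $I_g(z)=I_\phi(z)$. Write $\psi=(g',h')$. We have $I_{g'}(x)\subset I_\psi(x)$, and equality is possible only if $\psi$ is of equidimensional type at $x$. Hence
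\begin{equation}\label{gpart}
\delta^+_\psi(x)\leq\delta_{g'}(x).
\end{equation}
Now apply the statement for $\delta$ to $g$ and $g'$.
\end{proof}

\subsection{Multiple point spaces}

Let $M_k\subset\X^{(k)}$, $k\leq r$, be the closure of the set where the points $x_i$ are distinct. Thus $M_1=\X$. The symmetric group $\mathfrak S_k$ acts on $M_k$, and forgetting a point maps $M_k$ to $M_{k-1}$. For disjoint sets of indices $A,B$ we define the \emph{collision set}
\[
\Delta_{A,B}=\{x_i=x_j\text{ for some }i\in A,\ j\in B\}.
\]

Take the closure in $X^k\times\Hilb^k(X)$ of the set of $k$-tuples of distinct points, and let $H_k$ be its normalization. It is proper and birational over $X^k$, and finite over $\Hilb^k(X)$. Let $\mathcal B_k\subset H_k\times V$ consist of the pairs for which $\phi$ is constant on the subscheme. This is a vector subbundle of corank $(k-1)(m+\ell)$. So $\mathcal B_k$ is normal, and it maps properly and birationally onto $M_k$. It follows that $M_k$ has pure dimension, with
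\[
\codim M_k=(k-1)\ell
\]
at each of its points. The fiber $\Phi_p\subset H_k$ of $\mathcal B_k$ over $p=(x_1,\ldots,x_k;\phi)$ depends only on the points $x_i$ and the ideals $I_\phi(x_i)$. The Stein factorization of $\mathcal B_k\to M_k$ is the normalization of $M_k$, and this gives the following.

\begin{lemma}\label{stein}
The branches of $M_k$ at $p$ correspond bijectively to the connected components of $\Phi_p$. \qed
\end{lemma}

\subsection{Multisingularity loci}

\begin{definition}
A Zariski closed set $C\subset\X^{(a)}$, $a\leq r$, is a \emph{singularity locus} if membership of a point $(x_1,\ldots,x_a;\phi)\in\X^{(a)}$ in $C$ depends only on the points $x_i$ and on the classes of $\phi-\phi(x_i)$ modulo $\mm_{x_i}^{r+1}$. For singularity loci $C\subset\X^{(a)}$ and $C'\subset\X^{(b)}$, we let $C*C'$ be the open subset of $C\times_\Y C'$ where none of the first $a$ points equals any of the last $b$.
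\end{definition}

The sets $M_a$ are singularity loci, by their description as images of $\mathcal B_a$. So are the sets
\[
T_a=\{(x;\phi)\ :\ (x,\ldots,x;\phi)\in M_a\}\ \subset\ \{\delta\geq a\},
\]
and the set where the corank is at least $3$. For $a\leq r+1$ the sets $\{\delta\geq a\}$ and $\{\delta^+\geq a\}$ are singularity loci as well. Indeed, they are defined by conditions on the colengths of $I+\mm^a$ and $\mm I+\mm^a$, where $I=I_\phi(x)$ and $\mm=\mm_x$. Hence they are constructible, and they are closed by Lemma~\ref{usc}.

\begin{lemma}\label{product}
Let $C,C'$ be singularity loci, and let $p\in C*C'$.
\begin{enumerate}
\item[(a)] The branches of $C*C'$ at $p$ are the germs $P\times_\Y P'$, where $P$ and $P'$ are branches of $C$ and $C'$ at the projections of $p$. They satisfy
\begin{equation}\label{codimsum}
\codim(P\times_\Y P')=\codim P+\codim P'+\ell .
\end{equation}
\item[(b)] The fiber product over $\Y$ of the normalizations of $C$ and $C'$ is normal at the points over $p$.
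\item[(c)] The last $b$ points are distinct on a dense subset of $C*M_b$. For $a+b\leq r$, the set $M_a*M_b$ is the complement of the collision set in $M_{a+b}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose linear coordinates $t_1,\ldots,t_s$ such that $t_1$ separates the first $a$ points of $p$ from the last $b$. For $x\in X^a$ put
\[
\Lambda_x=\C[t_1,\ldots,t_s]\Big/\Big(\prod_{i=1}^a\big(t_\nu-t_\nu(x_i)\big)^{r+1}\ :\ \nu=1,\ldots,s\Big).
\]
The spaces $(\Lambda_x/\C)^{m+\ell}$ form a vector bundle $J_a$ over $X^a$. By the choice of $d$, the natural map $X^a\times V\to J_a$ is a surjection of vector bundles. By definition, $C$ is the preimage of a closed set $C_0\subset J_a$. In the same way $C'$ is the preimage of some $C_0'\subset J_b$.

Near $p$ the schemes defined by $\Lambda_x$ and $\Lambda_y$ are disjoint. Interpolating on their union, we see that
\[
\{(x,y;\phi)\in X^a\times X^b\times V\ :\ \phi(x_1)=\phi(y_1)\}\longrightarrow J_a\times J_b
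\]
is also a surjection of vector bundles. The set $C*C'$ is the preimage of $C_0\times C_0'$. Thus $C$, $C'$ and $C*C'$ are locally the products of $C_0$, $C_0'$ and $C_0\times C_0'$ with vector spaces, compatibly with the projections to $C_0$ and $C_0'$. Branches, normalizations and dense open sets of a product are obtained from those of the factors, and counting ranks gives (\ref{codimsum}).
\end{proof}

We will use two consequences at the base point. First, let $W$ be a branch of the closure of $C*C'$, and let $P,P'$ be any branches of $C,C'$ containing its projections. Every branch of $P\times_\Y P'$ that is not in the collision set lies in the closure of $C*C'$ and has codimension (\ref{codimsum}). So $W$ is one of these branches.

Second, let $C\subset\X$, and write $C*M_0=C$. The codimension of $C*M_b$ at a point is $b\ell$ plus the codimension of $C$ at the projection of that point. Forgetting one point therefore gives
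\begin{equation}\label{drop}
\codim (C*M_{b-1})\leq\codim(C*M_b)-\ell\qquad(b\geq1).
\end{equation}

\section{Collisions}

\subsection{From maps to germs}\label{cone}

Let $f:X^n\to\PP^{n+\ell}$ be finite, with $X$ normal and projective. The cone
\[
\hat X=\operatorname{Spec}\bigoplus_{t\geq0}H^0(X,f^*\OO(t))
\]
is a normal variety of dimension $m=n+1$, with vertex $o$. It has a finite $\C^*$-equivariant map $\hat f$ to $\C^{m+\ell}$. Away from $o$, the map $\hat f$ is locally the product of $f$ with the identity of $\C^*$. So it has the same $\delta$, $\delta^+$ and corank as $f$. An $r$-tuple point of $f$ lifts to an $r$-tuple point of $\hat f$, and scaling moves it to the vertex. Hence the base point lies in $M_r$.

In the setting of Section~\ref{unfolding}, a germ of codimension $c$ in $\X$ meets $X\times\{f\}$ in dimension at least $m-c$. It is therefore enough to bound the codimension of ramification loci in $\X$. Note that $\hat X$ is usually singular at $o$, even when $X$ is smooth.

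\subsection{Connectedness}

Grothendieck's theorem \cite[Exp.~XIII, Th.~2.1]{SGA2} (see also \cite[Ch.~19]{BS}) says that a subset cut out by $t$ equations in the spectrum of a complete local domain of dimension $u$ is connected in dimension $u-t-1$. Products of irreducible analytic germs are irreducible, and remain so after completion. Since $\Y$ is smooth we obtain the following form of the theorem.

\begin{theorem}[Grothendieck]\label{conn}
Let $P,P'$ be irreducible germs mapping to $\Y$. If the branches of $P\times_\Y P'$ are divided into two nonempty classes, then two branches from different classes meet in dimension at least $\dim P+\dim P'-\dim\Y-1$.
\end{theorem}

As a sample, here is the basic step of \cite{FH} and \cite{GL}.

\begin{lemma}\label{onepoint}
Let $w$ be $\delta$ or $\delta^+$, and let $P\subset\{w\geq a\}$ be an irreducible germ. If $P\times_\Y\X$ is larger than the diagonal, then $P\cap\{w\geq a+1\}$ has codimension at most $\ell+1$ in $P$.
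\end{lemma}

\begin{proof}
The germ $\X$ is irreducible since it is normal. The diagonal is a branch of $P\times_\Y\X$, since this space is finite over $P$. It meets another branch in dimension at least $\dim P-\ell-1$. Along the intersection $w\geq a+1$, by Lemma~\ref{usc}.
\end{proof}

\subsection{Collisions in codimension one}

The next two lemmas describe what must happen if points do not collide along a divisor.

\begin{lemma}\label{flat}
Let $W$ be an irreducible germ, and let $Z\subset W\times(X,z)$ be a subspace finite over $W$ that contains the graphs of maps $x_1,\ldots,x_k:W\to(X,z)$. Suppose that over a general point of $W$ the $x_i$ are distinct, and the lengths of the fiber at these points add up to at least the length of the central fiber. Then $\Delta_{A,B}$ has codimension one in $W$ for every decomposition $\{1,\ldots,k\}=A\sqcup B$ into nonempty sets.
\end{lemma}

\begin{proof}
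We may assume that $W$ is normal. By semicontinuity all fibers have the same length, and the general one is supported at the $x_i$. So $\OO_Z$ is a free $\OO_W$-module, and the support of $Z$ is the union of the graphs. Outside $\Delta_{A,B}$, the algebra $\OO_Z$ has an idempotent that equals $1$ on the graphs indexed by $A$ and $0$ on the others. If $\Delta_{A,B}$ had codimension at least two, this idempotent would extend over $W$. That is impossible, because the ring of the germ $Z$ is local.
\end{proof}

\begin{lemma}\label{split}
Let $M$ be a branch of $M_k$ at any point, and let $\{1,\ldots,k\}=A\sqcup B$ with $A,B$ nonempty. Let $P$ and $P'$ be branches of $M_{|A|}$ and $M_{|B|}$ containing the two projections of $M$. If $\dim(M\cap\Delta_{A,B})\leq\dim M-2$, then $M=P\times_\Y P'$.
\end{lemma}

\begin{proof}
Let $Z$ be the fiber product of the normalizations of $P$ and $P'$. It maps finitely onto $P\times_\Y P'$. By Lemma~\ref{product}, outside the collision set it is normal, of dimension
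\[
\dim P+\dim P'-\dim\Y=\dim M .
\]
So some branch $\tilde M$ of $Z$ maps onto $M$, and it meets other branches only over $M\cap\Delta_{A,B}$. By Theorem~\ref{conn} there are no other branches.
\end{proof}

\section{The known ramification theorems}

We recall the earlier results precisely. They are not used in our proof.

\begin{theorem}[Fulton--Hansen \cite{FH}]
An unramified morphism from a complete variety of dimension $n$ to $\PP^{n+\ell}$ is a closed embedding if $n\geq\ell+1$.
\end{theorem}

\begin{theorem}[Gaffney--Lazarsfeld \cite{GL}]
Let $X^n\to\PP^n$ be a finite morphism of degree at least $r$, with $X$ normal and $n\geq r-1$. The set of points where at least $r$ sheets come together is nonempty, of codimension at most $r-1$.
\end{theorem}

\begin{theorem}[Gaffney {\cite[Thm.~3.5]{G88}}]
Every component of the set of smoothable subschemes of length $r$ supported at $0\in\C^m$ has dimension at least $(m-1)(r-1)$.
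\end{theorem}

The last theorem is a local counterpart of our question for a smooth source germ. We quote it from \cite{SS}. We have not compared our statements with the full texts of \cite{G83} and \cite{G88}, and we claim no priority for special cases such as Morin maps, or for the non-sharp estimate in Theorem~\ref{lengththm}(c).

Two things make the general case harder. First, a sequence of collisions may stop at two singular points in the same fiber, lying on disjoint subvarieties of $X$. In a smooth germ two subvarieties always meet in at least the expected dimension, but in a projective manifold, or in its cone, they need not. Second, in high corank many points can collide simultaneously along a divisor. For example, the Gorenstein schemes in $\C^7$ with Hilbert function $(1,7,7,1)$ are smoothable \cite{BCR}. They form a family of dimension $111$ in the $112$-dimensional space of $16$-tuples. So one cannot assume that collisions happen two points at a time.

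\section{The general ramification theorem}

Throughout this section we write
\[
D=(r-1)(\ell+1).
\]

\begin{theorem}\label{main}
Let $X$ be a normal projective variety of dimension $n$, and let $f:X\to\PP^{n+\ell}$ be a finite morphism with an $r$-tuple point. If $n\geq D$, then the set $\{\delta_f^+\geq r\}$ is nonempty and has dimension at least $n-D$. In particular the same holds for $\{e_f\geq r\}$.
\end{theorem}

By Section~\ref{cone} and (\ref{compare}), this follows from a more precise statement about germs.

\begin{theorem}\label{local}
Let $X$ be a normal affine variety of dimension $m$, and let $f:X\to\C^{m+\ell}$ be a morphism with $\delta_f(o)<\infty$. Suppose that every neighborhood of $o$ contains an $r$-tuple point. Then at least one of the following holds.
\begin{enumerate}
\item[(A)] The set $\{\delta_f\geq r\}$ has codimension at most $D$ at $o$.
\item[(B)] The set $\{\delta_f^+\geq r\}$ has codimension at most $D-\ell-1$ at $o$.
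\end{enumerate}
If $X\setminus\{o\}$ is smooth, then {\rm(B)} can be replaced by
\begin{enumerate}
\item[(B$'$)] The set of points with $\delta^+_f\geq r$ and corank at least $3$ has codimension at most $D-\ell-2$ at $o$.
\end{enumerate}
\end{theorem}

The proof is in Section~\ref{proof}, after three preparatory steps. We use the notation of Section~\ref{unfolding}. By hypothesis the base point lies in $M_r$.

\subsection{Collisions with room to spare}

Let $w$ be $\delta$ or $\delta^+$, and let $\Omega\subset\X$ be a singularity locus. Put
\[
R_a=\Omega\cap\{w\geq a\},\qquad \kappa_b=\codim(R_{r-b}*M_b)+b\quad(0\leq b<r).
\]
Thus $\kappa_0=\codim R_r$, and $\kappa_b$ is the codimension we would reach if each of the $b$ remaining collisions cost one dimension.

\begin{proposition}\label{room}
For every $b$, either $\codim R_r\leq\kappa_b$, or $\codim R_{r+1}\leq\kappa_b+\ell-1$.
\end{proposition}

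\begin{proof}
Let $b\geq1$ and $\kappa_b<\infty$, and put $a=r-b$. By induction it suffices to prove that either $\kappa_{b'}\leq\kappa_b$ for some $b'<b$, or the second alternative holds. Let $W$ be a branch of the closure of $R_a*M_b$ with $\codim W=\kappa_b-b$. Write its points as $(x,y_1,\ldots,y_b;\psi)$. At a general point of $W$ these $b+1$ points are distinct.

If $b=1$, let $P$ be a branch of $R_a$ containing the projection of $W$. Then $\codim P=\codim W-\ell$, and Lemma~\ref{onepoint} gives $\kappa_0\leq\kappa_1$. So let $b\geq2$, and let $\Delta\subset W$ be the set where $x$ equals some $y_i$.

\smallskip
\emph{Case 1: $\Delta$ has a branch $W'$ of codimension one in $W$.} Suppose that exactly $j\geq1$ of the $y_i$ equal $x$ identically on $W'$. By Lemma~\ref{usc}, forgetting these points maps $W'$ into the closure of $R_{a+j}*M_{b-j}$. Hence
\[
\kappa_{b-j}\leq\codim W+1+b-j\leq\kappa_b.
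\]

\emph{Case 2: $\Delta$ has codimension at least two in $W$.} The graphs of $x,y_1,\ldots,y_b$ are distinct branches of $W\times_\Y\X$. By Theorem~\ref{conn}, the graph of $x$ meets some other branch over an irreducible germ $W'\subset W$ with
\[
\codim W'\leq\codim W+\ell+1.
\]
Suppose that exactly $j\geq0$ of the $y_i$ equal $x$ identically on $W'$. We claim that $w(x)\geq a+j+1$ on $W'$.

If $j=0$, this follows from Lemma~\ref{usc}, applied to the additional point supplied by the other branch. If $j\geq1$, that lemma gives $w(x)\geq a+j$. Suppose equality holds at a general point $p\in W'$, and let $z$ and $\phi$ be the values of $x$ and $\psi$ at $p$. We define a space $Z$ over a branch of $W$ at $p$, as follows.
\begin{itemize}
\item If $w=\delta$, take the fibers of $\psi$ through $x$, near $z$. The central length is $a+j$, and the length at $x$ is at least $a$.
\item If $w=\delta^+$ and $\phi$ is not of equidimensional type at $z$, take the same fibers. The central length is $a+j-1$, and the length at $x$ is at least $a-1$.
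\item If $w=\delta^+$ and $\phi$ is of equidimensional type at $z$, write $\psi=(g',h')$ as in Lemma~\ref{usc}, and take the fibers of $g'$. The central length is $a+j$, and the length at $x$ is at least $a$ by (\ref{gpart}).
\end{itemize}
In each case the general fiber contains $j$ further points $y_i$. By Lemma~\ref{flat}, $\Delta$ has codimension one in $W$ at $p$. This contradiction proves the claim.

It follows that $\codim(R_{a+j+1}*M_{b-j})\leq\codim W+\ell+1$. If $j<b$, then (\ref{drop}) gives
\[
\kappa_{b-j-1}\leq(\codim W+1)+(b-j-1)\leq\kappa_b .
\]
If $j=b$, then $\codim R_{r+1}\leq\kappa_b-b+\ell+1\leq\kappa_b+\ell-1$.
\end{proof}

\subsection{Symmetric branches}

\begin{proposition}\label{symmetric}
If every branch of $M_r$ is invariant under $\mathfrak S_r$, then $\codim T_r\leq D$.
\end{proposition}

\begin{proof}
Put $\tau_b=\codim(T_{r-b}*M_b)+b$. Then $\tau_{r-1}=D$ and $\tau_0=\codim T_r$. Given $b\geq1$ with $\tau_b<\infty$, we will find $b'<b$ with $\tau_{b'}\leq\tau_b$.

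Let $a=r-b$. By Lemma~\ref{product}(c), repeating the first point $a$ times embeds $T_a*M_b$, and hence its closure, in $M_r$. Let $W$ be a branch of this closure with $\codim W=\tau_b-b$. Choose a branch $M$ of $M_r$ containing $W$, a branch $P$ of $T_a$ containing the projection of $W$, and a branch $P'$ of $M_b$ containing the projection of $M$ to the last $b$ points. Let $Z=P\times_\Y P'$, and let $\Delta\subset Z$ be the collision set. The branches of $Z$ not contained in $\Delta$ have dimension
\[
\dim P+\dim P'-\dim\Y=\dim W,
\]
and $W$ is one of them.

The branch $M$ is invariant under the transposition of the indices $a$ and $a+1$. Therefore
\[
(x,y_1,y_2,\ldots,y_b;\psi)\longmapsto(x,x,y_2,\ldots,y_b;\psi)
\]
maps $W$ into $\Delta$. So $\dim\Delta\geq\dim W$, and $\Delta$ contains a branch of $Z$. By Theorem~\ref{conn}, some branch not contained in $\Delta$ meets $\Delta$ along an irreducible germ $W'$ of dimension at least $\dim W-1$.

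Suppose that exactly $j\geq1$ of the $y_i$ equal $x$ identically on $W'$. The germ $W'$ lies in the closure of $T_a*M_b$, hence in $M_r$. So forgetting these $j$ points maps it into the closure of $T_{a+j}*M_{b-j}$. Thus $\tau_{b-j}\leq\codim W+1+b-j\leq\tau_b$.
\end{proof}

\subsection{Clusters and their symmetries}

Let $p=(x_1,\ldots,x_k;\phi)\in M_k$. A \emph{cluster} at $p$ is a maximal set $K$ of indices for which the $x_i$ are all the same point $z$. If $c=|K|$, then $(z,\ldots,z;\phi)\in M_c$, and so $\delta_\phi(z)\geq c$. We call the cluster \emph{unibranch} if $M_c$ has only one branch at $(z,\ldots,z;\phi)$.

Part (b) below compares the multiple points of two germs that have the same local algebra but different values of $\ell$. A comparison of this kind is used for cohomology classes in \cite{MR}.

\begin{lemma}\label{cluster}
Let $K$ be a cluster at $p$, with $z$ and $c$ as above.
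\begin{enumerate}
\item[(a)] If $K$ is unibranch, then every branch of $M_k$ at the base point that contains $p$ is invariant under the permutations of $K$.
\item[(b)] If $K$ is not unibranch, then $\delta^+_\phi(z)=\delta_\phi(z)+1\geq c+1$.
\item[(c)] Suppose that $K$ is not unibranch, $X$ is smooth at $z$, and $p$ is a general point of a germ of codimension one in $M_k$. Then $c\geq3$, and $\phi$ has corank at least $3$ at $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Near $p$ we have $M_k=M_c*M_{k-c}$, or $M_k=M_c$ if $c=k$. By Lemma~\ref{product}(a), every branch of $M_k$ at $p$ is invariant under a permutation $\sigma$ of $K$. So if $M$ is a branch at the base point and $p\in M$, then $M\cap\sigma M$ has dimension $\dim M$. Hence $\sigma M=M$.

(b) We show that $K$ is unibranch if $\phi$ is of equidimensional type at $z$. Write $\phi=(g,h)$ with $I_g(z)=I_\phi(z)$. Apply Section~\ref{unfolding} to $g:X\to\C^m$ at $z$, and denote the resulting objects by $F':\X'\to\Y'$ and $M'_c$. The sets $\Phi$ attached to $(z,\ldots,z;\phi)$ and to $(z,\ldots,z;g)$ are equal. By Lemma~\ref{stein} it suffices to show that the germ $M_c'$ is irreducible.

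The map $F'$ is a branched covering of a ball. Its monodromy group is transitive, because $\X'$ is irreducible. The group is generated by loops around general points of the branch divisor, because the ball is simply connected. The following sets have codimension at least two: the singular locus of $\X'$; the smooth points of $\X'$ with $\delta\geq3$; and, by (\ref{codimsum}), the pairs of distinct ramification points in one fiber. So each of these loops acts as a transposition. A transitive group generated by transpositions is the full symmetric group.

Every branch of $M_c'$ has dimension $\dim\Y'$, and so dominates $\Y'$. The monodromy group is transitive on ordered $c$-tuples of distinct sheets. Hence there is only one branch.

(c) Clusters with $c=1$ are unibranch. So are clusters with $c=2$ at a smooth point, since then $\Phi=\PP(\ker d\phi_z)$. Hence $c\geq3$.

Near $p$ the given germ lies in $T_c*M_{k-c}$. By (\ref{codimsum}), $T_c$ has codimension at most $(c-1)\ell+1$ at $(z;\phi)$. Suppose the corank at $(z;\phi)$ is at most $2$. Then, near this point, $T_c$ is covered by the part of $\mathcal B_c$ over one-point subschemes of embedding dimension at most $2$ at smooth points of $X$. By Brian\c con's theorem \cite{B}, every subscheme supported at one point of a smooth surface is a limit of curvilinear subschemes supported there. The curvilinear one-point subschemes of length $c$ in an $m$-fold form a family of dimension $cm-(c-1)$. Hence $T_c$ has codimension at least $(c-1)\ell+c-1$ at $(z;\phi)$. This contradicts $c\geq3$.
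\end{proof}

\subsection{Proof of Theorem \ref{local}}\label{proof}

Since $\delta_f(o)\geq r$, statement (A) is trivial for $m\leq D$. So let $m>D$. We prove both versions of the theorem together, using Proposition~\ref{room} with $w=\delta^+$. In the \emph{general case} put $\Omega=\X$ and $\epsilon=1$. In the \emph{smooth case}, where $X\setminus\{o\}$ is smooth, let $\Omega$ be the set of corank at least $3$, and put $\epsilon=2$. Since $\{o\}\times V$ has codimension $m>D$, no $x_i$ equals $o$ at a general point of an irreducible germ of codimension at most $D$.

Suppose that the theorem fails. Then in $\X$ we have
\begin{equation}\label{fail}
\codim\{\delta\geq r\}>D,\qquad \codim R_r>D-\ell-\epsilon .
\end{equation}
Since $R_{r+1}\subset\{\delta\geq r\}$, Proposition~\ref{room} implies
\begin{equation}\label{noroom}
\kappa_b>D-\ell-\epsilon=(r-2)\ell+r-1-\epsilon\qquad(0\leq b<r).
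\end{equation}
We will show that every branch of $M_r$ is invariant under $\mathfrak S_r$. By Proposition~\ref{symmetric} this contradicts (\ref{fail}).

\medskip
\noindent\textbf{Step 1.} \emph{Let $E$ be an irreducible germ of codimension one in $M_{r-1}$ or in $M_r$. Then each cluster along $E$ is unibranch at some general point of $E$.}

Suppose that a cluster of size $c$ is not unibranch at any general point. By Lemma~\ref{cluster} it lies in $R_{c+1}$, and $c\geq1+\epsilon$. If $c=r$, then $\codim\{\delta\geq r\}\leq(r-1)\ell+1\leq D$, contradicting (\ref{fail}). If $c<r$, then
\[
\codim(R_{c+1}*M_{r-1-c})\leq(r-2)\ell+1 .
\]
For $E\subset M_{r-1}$ this is immediate, and for $E\subset M_r$ it follows from (\ref{drop}). Thus $\kappa_{r-1-c}\leq(r-2)\ell+r-c$, contradicting (\ref{noroom}).

By Lemma~\ref{cluster}(a) we conclude: if $x_i=x_j$ along a divisor in a branch of $M_{r-1}$ or $M_r$, then the transposition $(i\,j)$ preserves this branch.

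\medskip
\noindent\textbf{Step 2.} \emph{Let $N$ be a branch of $M_{r-1}$, and divide its indices into nonempty sets $A,B$. If no transposition $(i\,j)$ with $i\in A$, $j\in B$ preserves $N$, then $N\cap\Delta_{A,B}$ has codimension at least $\ell+2$ in $N$.}

Suppose that $N\cap\Delta_{A,B}$ has a branch $E$ with $\codim E\leq(r-1)\ell+1$. By Step~1, $E$ has codimension at least two in $N$. Let $p$ be a general point of $E$; it lies on no other branch of $N\cap\Delta_{A,B}$. Let $K$ be a cluster at $p$ containing indices $i\in A$ and $j\in B$, and let $c$ be its size.

In the smooth case, Lemma~\ref{split} shows that a branch of $N$ at $p$ has the form $P\times_\Y P'$. Its subset $\{x_i=x_j\}$ is the fiber product of $P$ and $P'$ over $\X$, and $\X$ is smooth at the relevant point. So this subset has dimension at least $\dim P+\dim P'-\dim\X\geq\dim N$, which is absurd.

In the general case, $K$ is not unibranch, by Lemma~\ref{cluster}(a). If $\delta=c$ at the cluster, then Lemma~\ref{flat}, applied to the fibers near the cluster, shows that $\Delta_{A,B}$ has codimension one in $N$ at $p$. This is not so. Hence $\delta\geq c+1$, and $\delta^+\geq c+2$ by Lemma~\ref{cluster}(b). If $c=r-1$, this contradicts (\ref{fail}). If $c\leq r-2$, then $E$ maps into the closure of $R_{c+2}*M_{r-1-c}$, and (\ref{drop}) gives
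\[
\kappa_{r-2-c}\leq(r-2)\ell+1+(r-2-c).
\]
This contradicts (\ref{noroom}).

\medskip
\noindent\textbf{Step 3.} \emph{Every branch of $M_r$ is invariant under $\mathfrak S_r$.}

Put $u=\dim M_r$. Let $M$ be a branch of $M_r$, and let $\{1,\ldots,r\}=A\sqcup B$ with $A,B$ nonempty. Call $A$ \emph{separated} for $M$ if $\dim(M\cap\Delta_{A,B})\leq u-2$. If $M$ has no separated set, then by Step~1 the transpositions preserving $M$ form a connected graph on $\{1,\ldots,r\}$, so they generate $\mathfrak S_r$.

It remains to show that separated sets do not exist. Suppose they do. Among all branches $M$ and all their separated sets $A$, choose a pair with $|A|$ minimal. By Lemma~\ref{split},
\begin{equation}\label{Msplit}
M=P\times_\Y P'
\end{equation}
for any branches $P$ of $M_{|A|}$ and $P'$ of $M_{|B|}$ containing the projections of $M$. If $|A|=1$, then $P=\X$, and $M\cap\Delta_{A,B}$ contains a copy of $P'$, whose dimension is $u+\ell$. Hence $|A|\geq2$.

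Fix $i_0\in A$ and put $A^-=A\setminus\{i_0\}$. Let $N$ be a branch of $M_{r-1}$ containing the image of $M$ under forgetting $x_{i_0}$. We choose $P'$ so that it contains the projection of $N$. For $i\in A^-$ and $j\in B$, let $\rho_{ij}$ be the operation that overwrites $x_j$ with $x_i$ and leaves the other points unchanged.

If $(i\,j)$ preserved $N$, then the $B$-part of every point of $\rho_{ij}(M)$ would lie in $P'$. By (\ref{Msplit}) we would have $\rho_{ij}(M)\subset M\cap\Delta_{A,B}$. This is impossible, because $\dim\rho_{ij}(M)=u$. Since $\dim N=u+\ell$, Step~2 now gives
\begin{equation}\label{small}
\dim(N\cap\Delta_{A^-,B})\leq u-2 .
\end{equation}
In particular, by Lemma~\ref{split},
\begin{equation}\label{Nsplit}
N=P^-\times_\Y P'
\end{equation}
for a branch $P^-$ of $M_{|A|-1}$.

Consider $N\times_\Y\X$, and call the new point $x_{i_0}$ again. Its branches are the graphs $\Gamma_k=\{x_{i_0}=x_k\}$ for $k\in A^-\cup B$, together with certain branches of $M_r$, by Lemma~\ref{product}. Apply Theorem~\ref{conn}, with the graphs indexed by $B$ as one class. We find an index $j\in B$, and a branch $M'$ in the other class, with
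\[
\dim(M'\cap\Gamma_j)\geq u-1 .
\]
By (\ref{small}), $M'$ is not a graph indexed by $A^-$. So $M'$ is a branch of $M_r$, and by Step~1 it is preserved by $(i_0\,j)$.

By the minimality of $|A|$, the set $A^-$ is not separated for $M'$. By (\ref{small}), collisions between $A^-$ and $B$ occur in $M'$ only in dimension at most $u-2$. Hence there is an $i\in A^-$ such that $x_i=x_{i_0}$ along a divisor in $M'$. By Step~1, $M'$ is preserved by $(i_0\,i)$, and therefore also by $(i\,j)$.

So the $B$-part of every point of $\rho_{ij}(M')$ lies in $P'$, while its $A^-$-part lies in $P^-$. By (\ref{Nsplit}), forgetting $x_{i_0}$ maps $\rho_{ij}(M')$ into $N\cap\Delta_{A^-,B}$. The image has dimension $u$, which contradicts (\ref{small}). This completes the proof of Theorems~\ref{local} and~\ref{main}. \qed

\subsection{The bound is sharp}

\begin{proposition}\label{sharp}
Let $n\geq\max\{1,(r-1)\ell\}$. There is a finite morphism $f$ from a smooth projective $n$-fold to $\PP^{n+\ell}$ that has an $r$-tuple point, and for which $\{e_f\geq r\}$ has dimension at most $n-D$. In particular this set is empty when $n<D$.
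\end{proposition}

\begin{proof}
Fix $q\in\PP^{n+\ell+1}$. Let $X$ be cut out by general forms $G_0,\ldots,G_\ell$ of degree $r$, and let $f$ be the projection from $q$. We may assume that $G_1,\ldots,G_\ell$ vanish at $q$. The lines through $q$ on which these $\ell$ forms vanish are defined by $r\ell$ equations in $\PP^{n+\ell}$. So such a line exists, and a general $G_0$ has $r$ distinct zeros on it. They form an $r$-tuple point.

The map has corank at most one, so $e_f=\delta_f$. For a fixed point $x\neq q$, vanishing to order $r$ at $x$ along the line $\overline{xq}$ imposes $r$ independent conditions on a form of degree $r$. For general forms, the set $\{\delta_f\geq r\}$ therefore has dimension at most $n+\ell+1-r(\ell+1)=n-D$.
\end{proof}

\section{Multisecants to smooth projective varieties}\label{secants}

For linear projections, Theorem~\ref{main} turns a multisecant space into a space with high contact at one point. If $x$ is an isolated point of $X\cap\Pi$ for a linear space $\Pi$, we define the intersection multiplicity at $x$ as the Samuel multiplicity of the ideal of $\Pi$ in $\OO_{X,x}$.

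\begin{theorem}\label{secant}
Let $X^n\subset\PP^{n+c}$ be smooth, and let $L$ be a $(k-1)$-plane disjoint from $X$, where $1\leq k\leq c$. Suppose that some $k$-plane containing $L$ meets $X$ in at least $r$ distinct points, and that
\[
n\geq(r-1)(c-k+1).
\]
Then some $k$-plane containing $L$ has intersection multiplicity at least $r$ with $X$ at a single point. These points form a set of dimension at least $n-(r-1)(c-k+1)$.
\end{theorem}

\begin{proof}
Projection from $L$ is a finite morphism with $\ell=c-k$. Its fibers are the intersections of $X$ with the $k$-planes containing $L$, and $e_f$ is the intersection multiplicity.
\end{proof}

For $k\leq2$ or $k\geq c-1$, Theorem~\ref{lengththm} below allows us to replace the intersection multiplicity by the length of the intersection. For example, suppose $n\geq3(c-1)$. If a line disjoint from $X$ lies in a $4$-secant plane, then it also lies in a plane whose intersection with $X$ has length at least $4$ at one point.

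Another application concerns singular varieties.

\begin{corollary}
Let $Y^n\subset\PP^{n+\ell}$ be a variety whose normalization is Cohen--Macaulay. If $Y$ has $r$ analytic branches at some point and $n\geq(r-1)(\ell+1)$, then at some point $Y$ has an analytic branch of multiplicity at least $r$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{main} to the normalization $f:X\to Y\subset\PP^{n+\ell}$. The points $x$ of $X$ correspond to the branches of $Y$, and $e_f(x)$ is the multiplicity of the corresponding branch.
\end{proof}

\section{Another ramification theorem}\label{length}

We now measure a singularity by the dimension of its local algebra.

\begin{theorem}\label{lengththm}
Let $X$ be a normal projective variety of dimension $n\geq(r-1)(\ell+1)$, and let $f:X\to\PP^{n+\ell}$ be a finite morphism with an $r$-tuple point. Put $R=\{\delta_f\geq r\}$.
\begin{enumerate}
\item[(a)] If $\ell\leq1$, then $R$ is nonempty, of codimension at most $(r-1)(\ell+1)$.
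\item[(b)] The same holds for every $\ell$ if $X$ is smooth and the set of points with $\delta_f\geq r-1$ and corank at least $3$ is empty or has codimension at least $(r-2)(\ell+1)$. In particular, for smooth $X$ it holds if $f$ has corank at most $2$, or if $\{\delta_f\geq r-1\}$ has the codimension of $A_{r-2}$.
\item[(c)] If $\ell\geq1$ and $n\geq r(\ell+1)-2$, then $R$ is nonempty, of codimension at most $r(\ell+1)-2$.
\end{enumerate}
\end{theorem}

\begin{proof}
Pass to the cone as in Section~\ref{cone}. Apply Proposition~\ref{room} with $w=\delta$, $\Omega=\X$ and $b=r-1$, so that $\kappa_b=D$. Since $R_{r+1}\subset R_r$, we obtain
\[
\codim R_r\leq D+\max\{\ell-1,0\}.
\]
This gives (a) and (c). In (b) the hypothesis excludes alternative (B$'$) of Theorem~\ref{local}, because $\delta^+\geq r$ implies $\delta\geq r-1$, and $D-\ell-2<(r-2)(\ell+1)$. So (A) holds.
\end{proof}

\begin{remark}
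The bounds in (a) and (b) are sharp, by Proposition~\ref{sharp}. We do not know whether $R$ can be empty when $\ell\geq2$ and
\[
(r-1)(\ell+1)\leq n\leq r(\ell+1)-3.
\]
For smooth $X$, Theorem~\ref{local} shows what such a map would have to look like. There would be a subvariety of codimension less than $(r-2)(\ell+1)$ along which the local algebra has dimension exactly $r-1$, has embedding dimension at least $3$, and is not a complete intersection.
\end{remark}

\end{document}
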